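\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Rr}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{assump}{}
\renewcommand{\theassump}{(A\arabic{assump})}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\title[Two-phase problems with a monotone transmission law]{Fully nonlinear two-phase problems with an arbitrary monotone transmission law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
{\sc Abstract.} We prove that viscosity solutions of two-phase free boundary problems for a homogeneous uniformly elliptic operator are Lipschitz continuous, in every dimension and for every unbounded monotone law relating the two normal derivatives. The operator need not be convex, its coefficients are only H\"older continuous, and the equation may degenerate on the interface. For laws with positive derivative we also classify the global solutions, and show that the interface is $C^{1,\theta}$ near every point where the negative phase does not vanish to first order. For the Laplacian these facts rest on the Alt--Caffarelli--Friedman monotonicity formula. We replace it by a decay estimate for a two-point excess.

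\section{Introduction}

This paper studies viscosity solutions of the free transmission problem
\begin{align}\label{eq:main}
\begin{cases}
|u|^{a(x)}F(D^2u,x)=f^\pm &\mbox{ in } \Omega^\pm:=B_1\cap\{\pm u>0\},\\
u^+_\nu=G(u^-_\nu,x) &\mbox{ on } \Gamma:=B_1\cap\{u=0\},
\end{cases}
\end{align}
where $B_1\subset\Rr^d$, $d\geq2$, $0\leq a\leq\bar a<1$, and $u^\pm_\nu$ are the one-sided derivatives in the normal direction pointing into $\Omega^+$. The function $G$ is nondecreasing in its first variable. Nothing is assumed about the set $\Gamma$.

When the interface is prescribed and regular, fully nonlinear transmission problems are well understood. De Silva, Ferrari and Salsa \cite{DFS18} treated flat interfaces, and Soria-Carro and Stinga \cite{SS} treated $C^{1,\alpha}$ ones; see \cite{E} for oblique conditions. Giovagnoli and Jesus \cite{GJ}, building on \cite{JS}, allowed the equation to degenerate like a power of the distance to a $C^{1,\alpha}$ interface. They showed that solutions are piecewise $C^{1,\alpha}$, and hence Lipschitz across it. Problem \eqref{eq:main} with $G(q,x)=q+g(x)$ is the analogue of theirs in which the interface is the zero set of the solution. The regularity of the interface then has to be proved.

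Such free interfaces are a principal motivation for the fixed-interface theory. For the Laplacian, Caffarelli's program \cite{C} uses the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF} (see \cite{CJK} for equations with sources) for two purposes. The formula gives the Lipschitz continuity of solutions for every increasing unbounded law $G$. It also shows that blow-ups with two nontrivial phases are two-plane solutions. The part of the program which says that Lipschitz or flat free boundaries are smooth has been extended to fully nonlinear operators by Wang \cite{W1}, Feldman \cite{Fe}, and De Silva, Ferrari and Salsa \cite{DFS15}. The last of these works takes the Lipschitz continuity of $u$ as a hypothesis. For concave operators, Wang \cite{W2} constructed particular Lipschitz solutions by Perron's method.

No analogue of the monotonicity formula is known for general fully nonlinear operators, and its two consequences have been recovered only in special cases. De Silva and Savin proved Lipschitz continuity for asymptotically linear laws \cite{DS1}. They also classified the global Lipschitz solutions when $F$ is homogeneous and concave \cite{DS2}. Caffarelli, De Silva and Savin \cite{CDS} handled very general problems in the plane, by arguments specific to two dimensions.

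Our purpose is to recover both consequences in all dimensions, with no convexity of $F$ and no condition on the growth rate of $G$. To our knowledge, the Lipschitz estimate is new even for Pucci's operators with $f^\pm=0$ and $G(q)=1+q^2$. The classification appears to be new for nonconvex operators even with the Bernoulli law $G(q)=\sqrt{1+q^2}$.

\section{Main result}

We write $|M|$ for the operator norm of $M\in S(d)$, and $u_\pm=\max\{\pm u,0\}$. A constant is \emph{universal} if it depends only on $d$ and on the numbers $\lambda,\Lambda,\gamma,\bar a$ in the following assumptions.

\begin{assump}[Ellipticity and homogeneity]\label{A1}
There are $0<\lambda\leq\Lambda$ such that, for $M,N\in S(d)$ with $N\geq0$ and for $t\geq0$,
\[
\lambda|N|\leq F(M+N,x)-F(M,x)\leq\Lambda|N|,\qquad F(tM,x)=tF(M,x).
\]
\end{assump}

\begin{assump}[Continuity and degeneracy]\label{A2}
The functions $a,f^\pm$ are continuous and bounded, and $0\leq a\leq\bar a<1$. There are $C_0\geq0$ and $\gamma>0$ such that
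\[
|F(M,x)-F(M,y)|\leq C_0|x-y|^\gamma|M|.
\]
\end{assump}

\begin{assump}[Monotone law]\label{A3}
The function $G:[0,\infty)\times B_1\to[0,\infty)$ is continuous, it is nondecreasing and unbounded in its first variable, and
\[
G(q,x)\leq(1+C_0|x-y|^\gamma)\,G(q,y).
\]
\end{assump}

\begin{assump}[Nondegenerate law]\label{A4}
The derivative $G_q$ exists and is continuous and positive on $(0,\infty)\times B_1$.
\end{assump}

After decreasing $\gamma$ and increasing $C_0$, we may and do assume $\gamma\leq\min\{1/3,1-\bar a\}$. We set $\|f\|=\max_\pm\|f^\pm\|_{L^\infty}$. The first theorem is the main result, and it does not use \ref{A4}.

\begin{Theorem}\label{Thm:Lip}
Assume \ref{A1}--\ref{A3}. Every viscosity solution of \eqref{eq:main} is locally Lipschitz in $B_1$. More precisely, there is $C$, depending only on $d,\lambda,\Lambda,\gamma,\bar a,C_0$, with the following property. Let $u$ be a bounded solution and $N_f=\|f\|+\|f\|^{1/(1+\bar a)}$. If $q>0$ and $p=G(q,0)>0$ satisfy
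\[
q\geq C\big(\|u_-\|_{L^\infty(B_1)}+N_f\big),\qquad p\geq C\big(\|u_+\|_{L^\infty(B_1)}+N_f\big),
\]
then
\[
\|Du_-\|_{L^\infty(B_{1/2})}\leq 2q,\qquad \|Du_+\|_{L^\infty(B_{1/2})}\leq 2(1+C_0)\,p.
\]
\end{Theorem}

The constant does not depend on the shape of $G$. If $f^\pm=0$ and both phases are present, the least admissible $q$ gives
\[
\min\left\{\frac{\|Du_+\|_{L^\infty(B_{1/2})}}{\|u_+\|_{L^\infty(B_1)}},\ \frac{\|Du_-\|_{L^\infty(B_{1/2})}}{\|u_-\|_{L^\infty(B_1)}}\right\}\leq C.
\]
This takes the place of the product bound that comes from \cite{ACF}. The next two theorems take the place of the second consequence of the formula.

\begin{Theorem}\label{Thm:Liouville}
Assume \ref{A1}--\ref{A4}, with $F$ and $G$ independent of $x$ and $f^\pm=0$. Let $u$ be a viscosity solution in $\Rr^d$ with $u(0)=0$ and $|u(x)|\leq C(1+|x|)$. Then either $u\geq0$, or
\[
u(x)=G(q)(x\cdot\nu)_+-q\,(x\cdot\nu)_-
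\]
for some $q>0$ and some unit vector $\nu$.
\end{Theorem}

\begin{Theorem}\label{Thm:FB}
Assume \ref{A1}--\ref{A4}. Let $u$ be a viscosity solution of \eqref{eq:main}, and let $x_0\in\Gamma$. Then exactly one of the following holds.
\begin{enumerate}[(i)]
\item $u_-(x)=o(|x-x_0|)$, so that all blow-ups at $x_0$ have only one phase.
\item For some $\theta\in(0,1)$, in a neighborhood of $x_0$ the set $\Gamma$ is a $C^{1,\theta}$ hypersurface and $u$ is $C^{1,\theta}$ up to $\Gamma$ from each side. Moreover $u^-_\nu>0$ there, and the transmission condition holds classically.
\end{enumerate}
\end{Theorem}

In case (ii), $|u|$ is comparable to $\dist(\cdot,\Gamma)$. So the $C^{1,\theta}$ interface and the distance-type degeneracy assumed in \cite{GJ} are here conclusions. We prove nothing about the interface at points of type (i), where it can be singular even for the Laplacian.

Let us discuss the assumptions. The condition $\bar a<1$ cannot be removed. For $a\equiv1$, the odd function $u(x_d)$ with $u'=\sqrt{-2\ln|u|}$ solves $|u|\Delta u=\mp1$ in $\Omega^\pm$. No test function touches it on $\Gamma$, and it is not Lipschitz. We use the same operator in both phases, and a law that does not depend on $\nu$. Some restriction of this kind is needed: it is observed in \cite{CDS} that Lipschitz continuity can fail for $d\geq3$ when both are dropped. Homogeneity is used in an essential way, whereas \cite{DS1} does not need it when $G'\to1$. However, the proof of Theorem \ref{Thm:Lip} uses the equation only through \eqref{eq:ineq} below. It therefore covers every operator at bounded distance from a homogeneous one, such as an Isaacs operator with bounded running costs.

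\subsection{Strategy of the results.}
Given a point $(p,q)$ on the graph of $G$, we divide the two phases by $p$ and $q$. By homogeneity the resulting function $w$ solves the same equation in each phase. We measure its failure to be $1$-Lipschitz by the excess
\[
\sup_{x,y}\big(w(x)-w(y)-|x-y|\big).
\]
In Section \ref{Section:excess} we show that a small excess decays faster than linearly with the scale, provided $(p,q)$ is moved a short distance along the graph. The graph may be nearly horizontal or nearly vertical, so only one of the two slopes is sure to increase. A cubic correction of $w$ lets us use the gain in that phase to control the other. Iterating gives Theorem \ref{Thm:Lip} in Section \ref{Section:Lip}.

The iteration yields a Lipschitz constant $1+C\mu$ when the excess is $\mu$. In Section \ref{Section:global} this linear dependence forces the blow-down of a global solution to attain its Lipschitz constant along a segment, and hence to be flat. Sections \ref{Section:stability} and \ref{Section:flat} contain the stability and flatness results needed to conclude, and Theorem \ref{Thm:FB} is proved in Section \ref{Section:gradient}.

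Several ingredients are borrowed. The doubling of variables with a concave modulus is due to Ishii and Lions \cite{IL}. Composing a solution with the inverse of a one-dimensional profile is a familiar device for two-point estimates, see \cite{AX}. Classifying global solutions through the maximum of the normalized gradient is the approach of \cite{DS2}. The correction of order $2-\bar a$ is modelled on the barriers of \cite{GJ}, and Section \ref{Section:flat} adapts the method of \cite{D,DFS15}. The new element is Lemma \ref{Lm:decay}.

\section{Preliminaries}\label{Section:preliminaries}

A \emph{test function with slopes $(\alpha,\beta)$ at $z$} is a function $\alpha\varphi_+-\beta\varphi_-$, where $\alpha,\beta>0$, $\varphi$ is $C^2$ near $z$, $\varphi(z)=0$ and $|D\varphi(z)|=1$. Touching is always local.

\begin{Definition}[Viscosity solution]
A function $u\in C(B_1)$ is a viscosity solution of \eqref{eq:main} if it solves the equation in $\Omega^\pm$ in the usual viscosity sense, and the following holds. If a test function with slopes $(\alpha,\beta)$ at $z\in\Gamma$ touches $u$ from above at $z$, then $\alpha\geq G(\beta,z)$. If it touches from below, then $\alpha\leq G(\beta,z)$.
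\end{Definition}

In particular, in the viscosity sense,
\begin{align}\label{eq:ineq}
|F(D^2u,x)|\leq\|f\|\,(1+|u|^{-\bar a})\quad\mbox{ in }\{u\neq0\}.
\end{align}

\begin{Remark}\label{Rmk:kink}
If $0\leq\alpha<\beta$, then $\alpha\varphi_+-\beta\varphi_-\leq\frac{\alpha+\beta}2\varphi-N\varphi^2$ near $z$ for every $N$. So a concave kink cannot touch from above a function with $F(D^2u,x)\geq-C$. Likewise a convex kink cannot touch a supersolution from below.

For $a\equiv0$ one often imposes the law only on $\partial\{u>0\}$, and the equation in the whole interior of $\{u\leq0\}$, as in \cite{DFS15,DS1}. By the above, no test function touches such a solution at a zero in that interior. Those solutions are therefore solutions in our sense.
\end{Remark}

A \emph{normalized law} is a continuous nondecreasing function $K:(0,\infty)\to[0,\infty)$ with $K(1)=1$.

\begin{Definition}
Let $K$ be a normalized law and $\delta\geq0$. We write $w\in\cS(K,\delta)$ if $w\in C(\overline{B_1})$ and, for some $F$ satisfying \ref{A1}, the following hold.
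\begin{enumerate}[(S1)]
\item $|F(M,x)-F(M,y)|\leq\delta|x-y|^\gamma|M|$.
\item $|F(D^2w,x)|\leq\delta(1+|w|^{-\bar a})$ in $B_1\cap\{w\neq0\}$, in the viscosity sense.
\item If a test function with slopes $(\alpha,\beta)$ touches $w$ from above at $z\in B_1$, then $(1+\delta|z|^\gamma)\alpha\geq K(\beta)$. If it touches from below, then $\alpha\leq(1+\delta|z|^\gamma)K(\beta)$.
\end{enumerate}
\end{Definition}

Let $u$ solve \eqref{eq:main}, let $\overline{B_\rho(z)}\subset B_1$, and let $q>0$ with $p=G(q,z)>0$. We set
\[
u_{z,\rho,q}(x)=\frac1\rho\Big(\frac{u_+}p-\frac{u_-}q\Big)(z+\rho x),\qquad K_{z,q}(\beta)=\frac{G(q\beta,z)}{p}.
\]
By homogeneity, \eqref{eq:ineq} and $\gamma\leq1-\bar a$, writing $m=\min\{p,q\}$, we have
\begin{align}\label{eq:scaling}
u_{z,\rho,q}\in\cS(K_{z,q},\delta),\qquad\delta=\rho^\gamma\max\big\{C_0,\ \|f\|(m^{-1}+m^{-1-\bar a})\big\}.
\end{align}
In the setting of Theorem \ref{Thm:Liouville} this holds with $\delta=0$ for every $\rho>0$. Similarly, for $w\in\cS(K,\delta)$ we set
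\[
w^{[q]}=\frac{w_+}{K(q)}-\frac{w_-}q,\qquad K^{[q]}(\beta)=\frac{K(q\beta)}{K(q)}.
\]
Then
\begin{align}\label{eq:scaling2}
\rho^{-1}w^{[q]}(\rho\,\cdot)\in\cS(K^{[q]},\rho^\gamma\delta)\quad\mbox{ for } q\geq1,\ 0<\rho\leq1.
\end{align}

The singular right-hand side is removed by the functions
\[
w^\sharp=w+c_1\delta|w|^{2-\bar a},\qquad w^\flat=w-c_1\delta|w|^{2-\bar a},\qquad c_1=\frac{96}{\lambda(1-\bar a)}.
\]

\begin{Lemma}\label{Lm:source}
Let $w$ satisfy {\rm(S2)} and $|w|\leq3/2$, with $\delta$ below a universal constant. Suppose $\varphi\in C^2$ touches $w^\sharp$ from above at $x$, where $w(x)\neq0$ and $|D\varphi(x)|\geq1/2$. Then $F(D^2\varphi(x),x)\geq0$. If instead $\varphi$ touches $w^\flat$ from below, then $F(D^2\varphi(x),x)\leq0$.
\end{Lemma}

\begin{proof}
Write $w^\sharp=\Theta(w)$, where $1/2\leq\Theta'\leq2$. The function $\phi=\Theta^{-1}(\varphi)$ touches $w$ from above at $x$. We have $|D\phi(x)|\geq1/4$ and $D^2\varphi=\Theta'D^2\phi+\Theta''D\phi\otimes D\phi$. By \ref{A1} and (S2), at $x$,
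\[
F(D^2\varphi,x)\geq-2\delta(1+|w|^{-\bar a})+\frac{\lambda c_1\delta(1-\bar a)}{16}|w|^{-\bar a}\geq0,
\]
because $1\leq2|w|^{-\bar a}$. The other case is symmetric.
\end{proof}

The next lemma describes the effect of a small change of unknown that may have a kink at the level zero.

\begin{Lemma}\label{Lm:touch}
Let $P(x,s)$ be continuous on $\overline{B_1}\times[-2,2]$, and suppose its restrictions to $\{s\geq0\}$ and $\{s\leq0\}$ have $C^2$ norm at most $N$. Let $\mu>0$ be small, depending on $N$ and universal constants, and let $w\in\cS(K,\mu^2)$ with $|w|\leq3/2$. Suppose $\varphi\in C^2$ touches $w^\sharp+\mu P(\cdot,w^\sharp)$ from above at $x\in B_1$, and $|D\varphi(x)-\nu|\leq N\mu$ for a unit vector $\nu$.
\begin{enumerate}[(a)]
\item If $w(x)\neq0$, then $F(D^2\varphi(x)-\mu H,x)\geq-C_N\mu^2$. Here
\[
H=P_{xx}+P_{xs}\otimes\nu+\nu\otimes P_{xs}+P_{ss}\,\nu\otimes\nu
\]
is evaluated at $(x,w^\sharp(x))$.
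\item If $w(x)=0$, then $(1+\mu^2)\alpha\geq K(\beta)$, where
\[
\alpha=\frac{\xi}{1+\mu P_s(x,0^+)},\quad\beta=\frac{\xi}{1+\mu P_s(x,0^-)},\quad\xi=|D\varphi(x)-\mu P_x(x,0)|.
\]
\end{enumerate}
If instead $\varphi$ touches $w^\flat+\mu P(\cdot,w^\flat)$ from below, the conclusions are $F(D^2\varphi(x)-\mu H,x)\leq C_N\mu^2$, with $H$ evaluated at $(x,w^\flat(x))$, and $\alpha\leq(1+\mu^2)K(\beta)$.
\end{Lemma}

\begin{proof}
(a) Near $x$, define $\phi$ implicitly by $\phi+\mu P(\cdot,\phi)=\varphi$. Then $\phi$ is $C^2$ and touches $w^\sharp$ from above at $x$. Differentiating gives $D\phi(x)=\nu+O(\mu)$ and
\[
D^2\varphi(x)=(1+\mu P_s)D^2\phi(x)+\mu H+O(\mu^2).
\]
The claim follows from Lemma \ref{Lm:source} and the homogeneity of $F$.

(b) Let $\hat\varphi=\varphi-\mu P(\cdot,0)$, so that $\hat\varphi(x)=0$ and $|D\hat\varphi(x)|=\xi$. As $z\to x$,
\[
\big(1+\mu P_s(x,0^\pm)+o(1)\big)\,w^\sharp(z)\leq\hat\varphi(z),
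\]
where $\pm$ is the sign of $w(z)$. Hence $w\leq w^\sharp\leq(\alpha'\hat\varphi_+-\beta'\hat\varphi_-)/\xi$ near $x$, whenever $\alpha'>\alpha$ and $0<\beta'<\beta$. Apply (S3) and let $(\alpha',\beta')\to(\alpha,\beta)$.

The statements for touching from below are proved in the same way.
\end{proof}

\section{Decay of the excess}\label{Section:excess}

We define
\[
E(w,r)=\sup_{x,y\in\overline{B_r}}\big(w(x)-w(y)-|x-y|\big).
\]

\begin{Lemma}\label{Lm:decay}
There are universal constants $C_*$, $\kappa\in(0,1/4)$ and $\mu_0\in(0,\kappa/4)$ with the following property. Let $K$ be any normalized law and $0<\mu\leq\mu_0$. Suppose that
\[
w\in\cS(K,\mu^2),\qquad|w(0)|\leq\kappa,\qquad E(w,1)\leq\mu.
\]
Let $q\geq1$ be such that $\max\{q,K(q)\}=1+C_*\mu$. Then
\[
E(w^{[q]},\kappa)\leq\tfrac12\kappa\mu.
\]
\end{Lemma}

Such a $q$ always exists, by the continuity of $K$.

\begin{proof}
Let $t>0$ be a small universal number, to be chosen, and set
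\[
A=t^{-16},\qquad\kappa=t^{17},\qquad C_*=4A.
\]
The constant $\mu_0$ is chosen after $t$, and the constants in $O(\cdot)$ may depend on $t$. Let $W=w^{[q]}$. By \eqref{eq:scaling2}, $W\in\cS(K^{[q]},\mu^2)$. Moreover
\begin{align}\label{eq:Wbound}
|W(x)|\leq|w(x)|\leq\kappa+|x|+\mu\leq3/2.
\end{align}

\emph{Step 1: the cubic correction.} Define
\[
h(s)=A\Big(\frac{s^3}6-\frac{s^2}2\Big)\ \mbox{ if } q=1+C_*\mu,\qquad h(s)=A\Big(\frac{s^3}6+\frac{s^2}2\Big)\ \mbox{ otherwise}.
\]
In the first case, $h'\leq C_*$ on $[-2,0]$ and $h'\leq0$ on $[0,2]$. In the second case $K(q)=1+C_*\mu$, and the roles of the two intervals are exchanged. In both cases
\[
0<1+\mu h'\leq K(q)\ \mbox{ on }[0,2],\qquad0<1+\mu h'\leq q\ \mbox{ on }[-2,0].
\]
Since $w=K(q)W_+-qW_-$ and $E(w,1)\leq\mu$, it follows that
\begin{align}\label{eq:start}
W(x)-W(y)+\mu\big(h(W(x))-h(W(y))\big)\leq|x-y|+\mu\quad\mbox{ for } x,y\in\overline{B_1}.
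\end{align}
We also record that $h'(0)=0$, $h'''=A$, and $|h(s)|\leq As^2$ on $[-2,2]$.

\emph{Step 2: the two-point function.} Let
\[
\chi(r)=t^9r^{1+\gamma},\qquad b(x)=16|x|^2+4t^9,\qquad R(x,s)=b(x)|s|-65s^2-4|x|^4.
\]
The term $-4|x|^4$ localizes, and the kink $b(x)|s|$ will keep maximum points away from the interface. We have $0\leq\chi'\leq2t^9$ on $[0,2]$. From $16|x|^2|s|\leq|x|^4+64s^2$ and $4t^9|s|\leq s^2+4t^{18}$ we get
\begin{align}\label{eq:R}
-65s^2-4|x|^4\leq R(x,s)\leq-3|x|^4+4t^{18}.
\end{align}
Set $\omega(r)=r-\mu\chi(r)$ and
\[
v_1=W^\sharp+\mu(h+R)(\cdot,W^\sharp),\qquad v_2=W^\flat+\mu(h-R)(\cdot,W^\flat),
\]
\[
Z(x,y)=v_1(x)-v_2(y)-\omega(|x-y|).
\]
Since $W^\sharp$ and $W^\flat$ differ from $W$ by $O(\mu^2)$, we have, with $r=|x-y|$,
\begin{equation}\label{eq:Z}
\begin{aligned}
Z(x,y)={}&W(x)-W(y)-r+\mu\big(h(W(x))-h(W(y))\big)\\
&+\mu\big(R(x,W(x))+R(y,W(y))+\chi(r)\big)+O(\mu^2).
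\end{aligned}
\end{equation}
We claim that
\begin{align}\label{eq:claim}
Z\leq9t^{18}\mu\quad\mbox{ in }\overline{B_1}\times\overline{B_1}.
\end{align}
Suppose not, and let $(x,y)$ be a maximum point of $Z$. On the diagonal, \eqref{eq:R} gives $Z\leq8t^{18}\mu+O(\mu^2)$. If $|x|=1$ or $|y|=1$, then \eqref{eq:start} and \eqref{eq:R} give
\[
Z\leq\mu(1-3+8t^{18}+4t^9)+O(\mu^2)<0.
\]
Hence $x,y\in B_1$ and $r>0$. Let $\nu=(x-y)/r$.

\emph{Step 3: neither point is on the interface.} Suppose $W(x)=0$. Up to an additive constant, $z\mapsto\omega(|z-y|)$ touches $v_1$ from above at $x$, with gradient $(1-\mu\chi'(r))\nu$. We apply Lemma \ref{Lm:touch}(b) with $P=h+R$. Here $P_s(x,0^\pm)=\pm b(x)$, and
\[
|\xi-1|\leq\mu\big(\chi'(r)+16|x|^3\big)\leq\mu\big(b(x)-2t^9\big).
\]
Therefore
\[
\alpha=\frac\xi{1+\mu b(x)}\leq1-t^9\mu,\qquad\beta=\frac\xi{1-\mu b(x)}\geq1.
\]
By monotonicity $K^{[q]}(\beta)\geq1$, so $(1+\mu^2)(1-t^9\mu)\geq1$. This is false for small $\mu$.

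If $W(y)=0$, we touch $v_2$ from below and take $P=h-R$. The same computation gives $\alpha\geq1+t^9\mu$ and $\beta\leq1$. This contradicts $\alpha\leq(1+\mu^2)K^{[q]}(\beta)\leq1+\mu^2$.

\emph{Step 4: the two points are not both in the phases.} Let
\[
B=\omega''(r)\,\nu\otimes\nu+\frac{\omega'(r)}r(I-\nu\otimes\nu),
\]
so that $|B|\leq1/r$. We use the theorem on sums \cite[Theorem 3.2]{CIL} with parameter $r/4$. It provides $(\omega'(r)\nu,X)\in\overline J^{2,+}v_1(x)$ and $(\omega'(r)\nu,Y)\in\overline J^{2,-}v_2(y)$ such that
\[
-\frac6r\,I\leq\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\leq\begin{pmatrix}B'&-B'\\-B'&B'\end{pmatrix},\qquad B'=B+\frac r2B^2.
\]
Testing on the vectors $(e,e)$, $(\nu,-\nu)$ and $(0,e)$, we find
\begin{align}\label{eq:XY}
X\leq Y,\qquad(Y-X)\nu\cdot\nu\geq2\mu\chi''(r),\qquad|Y|\leq6/r.
\end{align}
Since $W(x),W(y)\neq0$, Lemma \ref{Lm:touch}(a) extends by continuity to these limiting jets. It gives
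\[
F(X-\mu H_1,x)\geq-O(\mu^2),\qquad F(Y-\mu H_2,y)\leq O(\mu^2),
\]
where
\[
\big|H_1-h''(W^\sharp(x))\,\nu\otimes\nu\big|+\big|H_2-h''(W^\flat(y))\,\nu\otimes\nu\big|\leq C_1.
\]
The constant $C_1$ comes from the second derivatives of $R$ in $\{s\neq0\}$. These do not involve $t$, so $C_1$ is absolute. By (S1) and \eqref{eq:XY},
\begin{align}\label{eq:diff}
F(Y-\mu H_2,x)-F(X-\mu H_1,x)\leq O(\mu^2r^{\gamma-1}).
\end{align}
On the other hand, $Z(x,y)>0$ implies $W^\sharp(x)-W^\flat(y)\geq r-O(\mu)$. As $h'''=A$, we obtain
\[
(Y-\mu H_2)-(X-\mu H_1)\geq\big(Y-X+\mu Ar\,\nu\otimes\nu\big)-\big(C_1\mu+O(\mu^2)\big)I.
\]
By \eqref{eq:XY}, the first matrix on the right is nonnegative and has norm at least $\mu(2\chi''(r)+Ar)$. So \ref{A1} and \eqref{eq:diff} give
\[
\lambda\big(2\chi''(r)+Ar\big)\leq\Lambda C_1+O(\mu r^{\gamma-1}).
\]
Since $\chi''(r)\geq\gamma t^9r^{\gamma-1}$, the last term is at most $\lambda\chi''(r)$ when $\mu$ is small. Thus
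\[
\chi''(r)+Ar\leq\Lambda C_1/\lambda.
\]
If $r\geq t^{15}$, then $Ar\geq1/t$. If $r\leq t^{15}$, then $\gamma\leq1/3$ gives $\chi''(r)\geq\gamma t^9r^{-2/3}\geq\gamma/t$. We reach a contradiction by requiring $\gamma/t>\Lambda C_1/\lambda$. This proves \eqref{eq:claim}.

\emph{Step 5: conclusion.} In $\overline{B_\kappa}$ we have $|W|\leq3\kappa$, by \eqref{eq:Wbound}. From \eqref{eq:R}, \eqref{eq:Z} and \eqref{eq:claim},
\[
E(W,\kappa)\leq\mu\big(9t^{18}+18A\kappa^2+C\kappa^2\big)+O(\mu^2)\leq C\,t\,\kappa\mu+O(\mu^2),
\]
with $C$ absolute, because $t^{18}=A\kappa^2=t\kappa$. We fix $t$ so that also $Ct\leq1/4$, and then take $\mu_0$ small.
\end{proof}

\section{Lipschitz regularity}\label{Section:Lip}

Let $\lip w(z)=\limsup_{x\to z}|w(x)-w(z)|/|x-z|$. Recall that a continuous function with $\lip w\leq L$ at every point of a ball is $L$-Lipschitz in that ball.

\begin{Proposition}\label{Pro:lip}
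There are universal constants $\mu_1$ and $C$, with $C\mu_1\leq1$, such that the following holds for every normalized law $K$. If $0<\mu\leq\mu_1$, $w\in\cS(K,\mu^2)$ and $E(w,1)\leq\mu$, then
\[
\lip w(0)\leq1+C\mu.
\]
\end{Proposition}

\begin{proof}
Let $\eta=\max\{1/2,\kappa^{\gamma/2}\}$, $\mu_j=\eta^j\mu$, $w_0=w$ and $K_0=K$. Suppose that $w_j\in\cS(K_j,\mu_j^2)$ and $E(w_j,1)\leq\mu_j$. If $|w_j(0)|\leq\kappa$, take $q_j$ from Lemma \ref{Lm:decay} and set
\[
w_{j+1}=\kappa^{-1}w_j^{[q_j]}(\kappa\,\cdot),\qquad K_{j+1}=K_j^{[q_j]}.
\]
By that lemma and \eqref{eq:scaling2}, $w_{j+1}$ has the same properties at step $j+1$. If $|w_j(0)|>\kappa$, we stop. At every step that is reached,
\begin{align}\label{eq:product}
\kappa^{-j}w(\kappa^jx)=P_j\,(w_j)_+(x)-Q_j\,(w_j)_-(x),
\end{align}
with $1\leq P_j,Q_j\leq\prod_i(1+C_*\mu_i)\leq1+C\mu$.

Suppose first that $w(0)=0$. The process never stops. For $\kappa^{j+1}\leq|x|\leq\kappa^j$ we get
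\[
|w(x)|\leq(1+C\mu)(|x|+\mu_j\kappa^j)\leq(1+C\mu)(1+\mu_j/\kappa)|x|,
\]
which proves the claim in this case.

Suppose now that $w(0)\neq0$. By \eqref{eq:product}, the process stops at some $j\geq0$. Since $E(w_j,1)\leq\kappa/4$, we have $|w_j|\geq\kappa/4$ in $B_{\kappa/2}$. Hence
\[
\hat w(x)=\frac2\kappa\Big(w_j\big(\tfrac\kappa2x\big)-w_j(0)\Big)
\]
satisfies $|F(D^2\hat w,x)|\leq C\mu^2$ in all of $B_1$, for the rescaled operator, and $E(\hat w,1)\leq C\mu$. By Remark \ref{Rmk:kink}, $\hat w$ satisfies (S3) with the law $K(\beta)=\beta$. The first case applies to $\hat w$ and gives $\lip w_j(0)=\lip\hat w(0)\leq1+C\mu$. We conclude by \eqref{eq:product}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Lip}]
Fix $\rho\leq1/4$ with $C_0\rho^\gamma\leq\mu_1^2$. Let $z\in B_{1/2}$ and $w=u_{z,\rho,q}$. By \ref{A3},
\[
(1+C_0)^{-1}p\leq G(q,z)\leq(1+C_0)p.
\]
If the constant $C$ in the statement is large, then \eqref{eq:scaling} gives $w\in\cS(K_{z,q},\mu_1^2)$. We also have $E(w,1)\leq\operatorname{osc}w\leq\mu_1$. By Proposition \ref{Pro:lip}, $\lip w(0)\leq2$. Therefore $\lip u_-(z)\leq2q$ and $\lip u_+(z)\leq2G(q,z)$, which is the estimate.

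Since $G$ is unbounded, an admissible $q$ always exists. Rescaling to balls compactly contained in $B_1$ gives the first assertion.
\end{proof}

\section{A stability result}\label{Section:stability}

\begin{Lemma}\label{Lm:stability}
Let $w_k\in\cS(K,\delta_k)$, with operators $F_k$, where $\delta_k\to0$. Suppose that $w_k\to w$ uniformly and $F_k\to F$ locally uniformly. Then $w\in\cS(K,0)$, with operator $F$.
\end{Lemma}

\begin{proof}
Property (S1) is clear, and (S2) is the usual stability of viscosity solutions in the open set $\{w\neq0\}$. To prove (S3), suppose that $\alpha\varphi_+-\beta\varphi_-$ touches $w$ from above at $z$ and $\alpha<K(\beta)$. Choose $\alpha'>\alpha$ and $\beta'\in(0,\beta)$ with $\alpha'<K(\beta')$. Set $W=w_+/\alpha'-w_-/\beta'$, and define $W_k$ from $w_k$ in the same way.

Near $z$ we have $W\leq\varphi-c|\varphi|$ for some $c>0$. Hence
\[
\tilde\varphi=\varphi-N\varphi^2+|x-z|^2
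\]
touches $W$ strictly from above at $z$, for every $N$. Fix $N$ so that $F(D^2\tilde\varphi(z))<0$.

The functions $W_k$ satisfy (S2) with constant $C\delta_k$, and they are small near $z$. Define $W_k^\sharp$ with this constant. Then $W_k^\sharp-\tilde\varphi$ has a local maximum at points $z_k\to z$, and Lemma \ref{Lm:source} forces $W_k(z_k)=0$ for large $k$. So a test function with slopes $(\alpha'\xi_k,\beta'\xi_k)$ touches $w_k$ from above at $z_k$, where $\xi_k=|D\tilde\varphi(z_k)|\to1$. In the limit, (S3) gives $\alpha'\geq K(\beta')$, a contradiction. Touching from below is symmetric.
\end{proof}

\section{Flat interfaces}\label{Section:flat}

The flatness theorem of \cite{DFS15} does not cover a singular right-hand side, so we prove the version we need. Let $T=B_1\cap\{x_d=0\}$ and $B_1^\pm=B_1\cap\{\pm x_d>0\}$. We use the following result on fixed interfaces.

\begin{Theorem}[\cite{DFS18}]\label{Thm:DFS}
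Let $F$ satisfy \ref{A1} and be independent of $x$, and let $\tau\in[1/\tau_0,\tau_0]$. Let $\psi\in C(B_1)$, with $|\psi|\leq1$, be a viscosity solution of
\begin{align}\label{eq:linear}
F(D^2\psi)=0\ \mbox{ in } B_1^\pm,\qquad\psi^+_{x_d}=\tau\,\psi^-_{x_d}\ \mbox{ on } T.
\end{align}
Then there are $\zeta'\in\Rr^{d-1}$ and $\zeta^\pm\in\Rr$, bounded by $C$, such that $\zeta^+=\tau\zeta^-$ and
\[
\big|\psi(x)-\psi(0)-\zeta'\cdot x'-\zeta^+(x_d)_++\zeta^-(x_d)_-\big|\leq C|x|^{1+\theta_0}\quad\mbox{ in } B_{1/2}.
\]
The constants $C$ and $\theta_0>0$ depend only on $d,\lambda,\Lambda,\tau_0$.
\end{Theorem}

The condition on $T$ is tested with functions $Q(x')+\zeta^+(x_d)_+-\zeta^-(x_d)_-$, where $Q$ is a quadratic polynomial. The constants are uniform in $\tau$ because dilating $x_d$ in $B_1^-$ reduces the problem to $\tau=1$ with two operators, a case included in \cite{DFS18}.

\begin{Lemma}[Improvement of flatness]\label{Lm:flat}
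Let $\mathcal K$ be a family of normalized laws whose restrictions to $[1/2,2]$ form a compact subset of $C^1$, with $K'(1)>0$ for all $K\in\mathcal K$. There are $r,\epsilon_0\in(0,1/2)$ and $C$, depending only on $\mathcal K$ and universal constants, with the following property. Suppose that $K\in\mathcal K$, $0<\epsilon\leq\epsilon_0$, $|\nu|=1$ and
\[
w\in\cS(K,\epsilon^2),\qquad w(0)=0,\qquad|w-x\cdot\nu|\leq\epsilon\ \mbox{ in } B_1.
\]
Then there are $q$ and a unit vector $\nu'$ such that $|q-1|+|\nu'-\nu|\leq C\epsilon$ and
\[
|w^{[q]}-x\cdot\nu'|\leq\tfrac12\epsilon r\quad\mbox{ in } B_r.
\]
\end{Lemma}

\begin{proof}
Choose $\tau_0$ with $K'(1)\in[1/\tau_0,\tau_0]$ for all $K\in\mathcal K$. With the constants of Theorem \ref{Thm:DFS}, fix $r$ so that $Cr^{\theta_0}\leq1/4$. We may take $\nu=e_d$. Suppose the conclusion fails along a sequence $w_k,K_k,F_k$ with $\epsilon_k\to0$. After passing to a subsequence, $K_k\to K$ in $C^1([1/2,2])$ and $F_k\to F$, with $F$ independent of $x$. Set $\tau=K'(1)$ and
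\[
\psi_k=(w_k-x_d)/\epsilon_k.
\]
On compact subsets of $B_1^\pm$ we have $|F_k(D^2\psi_k,x)|\leq C\epsilon_k$. By the Krylov--Safonov estimate \cite[Chapter 4]{CC}, a subsequence converges locally uniformly in $B_1^\pm$ to a solution $\psi$ of $F(D^2\psi)=0$. Let $\overline\psi$ and $\underline\psi$ be the upper and lower half-relaxed limits of $\psi_k$ in $B_1$. Both equal $\psi$ off $T$.

\emph{Step 1: the limiting condition on $T$.} Let $z\in T$. Let $\phi$ be continuous near $z$ and smooth up to $T$ from each side, with
\[
F(D^2\phi^\pm(z))<0,\qquad\phi^+_{x_d}(z)<\tau\phi^-_{x_d}(z).
\]
We claim that $\overline\psi-\phi$ has no local maximum at $z$. Otherwise we may assume the maximum is strict, by adding $|x-z|^4$ to $\phi$. Set $v_k=w_k^\sharp-\epsilon_k\phi(x',w_k^\sharp)$. Then, uniformly near $z$,
\[
(v_k-x_d)/\epsilon_k=\psi_k-\phi+o(1).
\]
So along a subsequence, $x_d$ plus a constant touches $v_k$ from above at points $z_k\to z$. We apply Lemma \ref{Lm:touch}, which is local, with $P=-\phi$, $\mu=\epsilon_k$ and $\nu=e_d$.

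If $w_k(z_k)\neq0$ for infinitely many $k$, part (a) gives $F(D^2\phi^\pm(z))\geq0$ for one of the two signs. Otherwise part (b) applies with $\xi=1+O(\epsilon_k^2)$, and gives
\[
1+\epsilon_k\phi^+_{x_d}(z)+o(\epsilon_k)\geq K_k\big(1+\epsilon_k\phi^-_{x_d}(z)+o(\epsilon_k)\big)=1+\epsilon_k\tau\phi^-_{x_d}(z)+o(\epsilon_k).
\]
Both are contradictions. In the same way, $\underline\psi-\phi$ has no local minimum at $z$ if $\phi$ satisfies the reversed strict inequalities.

\emph{Step 2: continuity across $T$.} Take a ball centered on $T$ and compactly contained in $B_1$, and rescale it to $B_1$. Let $M=\sup\overline\psi$ and $m=\inf\underline\psi$ on its closure, and let $\bar x=e_d/4$. Assume $\psi(\bar x)\geq(M+m)/2$; the other case is symmetric. By the Harnack inequality, $\psi-m\geq c(M-m)$ in $\overline{B_{1/8}(\bar x)}$. Define
\[
\phi(x)=|y-\bar x|^{-N}-\Big(\frac14+\frac1{8(1+\tau)}\Big)^{-N},\qquad y=\Big(x',\,(x_d)_+-\frac{(x_d)_-}{2\tau}\Big).
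\]
The set $\{\phi>0\}$ contains the origin and is compactly contained in $B_1$. On $T$ we have $\tau\phi^-_{x_d}=\frac12\phi^+_{x_d}<\phi^+_{x_d}$. For large $N$ we have $F(D^2\phi^\pm)>0$ away from $\bar x$.

For small $c'>0$, the function $\underline\psi-m-c'(M-m)\phi$ is nonnegative on the boundary of $\{\phi>0\}\setminus\overline{B_{1/8}(\bar x)}$. By the equation and Step 1, it has no negative minimum inside this set. Hence $M-m$ decreases by a fixed factor on a smaller concentric ball. Iterating, we get $\overline\psi=\underline\psi$ on $T$.

Thus $\psi_k$ converges locally uniformly in $B_1$ to a continuous function $\psi$, with $\psi(0)=0$. It is a viscosity solution of \eqref{eq:linear}. Indeed, suppose a test function touches $\psi$ from above on $T$ with $\zeta^+<\tau\zeta^-$. Adding $c|x_d|-Nx_d^2$ to it, with $c$ small and $N$ large, contradicts Step 1. Touching from below is symmetric.

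\emph{Step 3: conclusion.} Take $\zeta',\zeta^\pm$ from Theorem \ref{Thm:DFS}. Set $q_k=1+\epsilon_k\zeta^-$, and let $\nu_k$ be the unit vector in the direction of $(\epsilon_k\zeta',1)$. Then $K_k(q_k)=1+\epsilon_k\zeta^++o(\epsilon_k)$. So in $B_r$,
\[
w_k^{[q_k]}-x\cdot\nu_k=\epsilon_k\big(\psi-\zeta'\cdot x'-\zeta^+(x_d)_++\zeta^-(x_d)_-\big)+o(\epsilon_k).
\]
For large $k$ the right-hand side is at most $\epsilon_kr/2$ in absolute value, a contradiction.
\end{proof}

\begin{Corollary}\label{Cor:flat}
Assume \ref{A1}--\ref{A4}, and fix $q>0$ and a compact set $D\subset B_1$. There are positive constants $\epsilon_1,\rho_1,\theta,C$ with the following property. Suppose that $u$ solves \eqref{eq:main}, $z\in D\cap\Gamma$, $\rho\leq\rho_1$, $|\nu|=1$ and
\[
|u_{z,\rho,q}-x\cdot\nu|\leq\epsilon_1\quad\mbox{ in } B_1.
\]
Then there are $q_z\in[q/2,2q]$ and a unit vector $\nu_z$, with $|\nu_z-\nu|\leq1/4$, such that
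\[
|u(x)-U_z(x)|\leq C\rho^{-\theta}|x-z|^{1+\theta}\quad\mbox{ in } B_\rho(z),
\]
where
\[
U_z(x)=G(q_z,z)\big((x-z)\cdot\nu_z\big)_+-q_z\big((x-z)\cdot\nu_z\big)_-.
\]
In the setting of Theorem \ref{Thm:Liouville} there is no restriction on $\rho$.
\end{Corollary}

\begin{proof}
By \ref{A4}, Lemma \ref{Lm:flat} applies to the family of laws $K_{z,q'}$ with $z\in D$ and $q'\in[q/2,2q]$. Let $\eta=\max\{1/2,r^{\gamma/2}\}$, and define $\theta$ by $r^\theta=\eta$. If $\rho_1$ is small, \eqref{eq:scaling} gives
\[
u_{z,r^j\rho,q'}\in\cS\big(K_{z,q'},(\eta^j\epsilon_1)^2\big)\quad\mbox{ for all } j\geq0\mbox{ and } q'\in[q/2,2q].
\]
In the setting of Theorem \ref{Thm:Liouville} this holds for every $\rho$. Starting from $q_0=q$ and $\nu_0=\nu$, the lemma yields $q_j$ and $\nu_j$ with
\[
|u_{z,r^j\rho,q_j}-x\cdot\nu_j|\leq\eta^j\epsilon_1\ \mbox{ in } B_1,\qquad|q_{j+1}/q_j-1|+|\nu_{j+1}-\nu_j|\leq C\eta^j\epsilon_1.
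\]
If $\epsilon_1$ is small, all $q_j$ stay in $[q/2,2q]$ and $|\nu_j-\nu|\leq1/4$. The limits $q_z$ and $\nu_z$ have the required properties.
\end{proof}

\section{Global solutions}\label{Section:global}

\begin{proof}[Proof of Theorem \ref{Thm:Liouville}]
Applying Theorem \ref{Thm:Lip} to $u(R\,\cdot)/R$ and letting $R\to\infty$, we see that $u$ is globally Lipschitz. Assume $u_-\not\equiv0$. Let $q_*$ be the least $q$ for which $u_+/G(q)-u_-/q$ is $1$-Lipschitz in $\Rr^d$. Then $q_*>0$, and by continuity the Lipschitz constant of
\[
w=u_+/G(q_*)-u_-/q_*
\]
is exactly $1$. Let $K=K_{0,q_*}$. Along a sequence $R_j\to\infty$, the functions $w_j=w(R_j\,\cdot)/R_j$ converge locally uniformly to a $1$-Lipschitz function $w_\infty$. By Lemma \ref{Lm:stability}, $w_\infty$ is a global solution with law $K$.

\emph{Step 1: there are $x\neq y$ with $w_\infty(x)-w_\infty(y)=|x-y|$.} Suppose not, and fix a small $\ell>0$. By compactness there is $\epsilon>0$ such that, for large $j$,
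\[
w_j(x)-w_j(y)\leq(1-\epsilon)|x-y|\quad\mbox{ for } x,y\in\overline{B_1}\mbox{ with }|x-y|\geq\ell.
\]
Let $q=1-s$, with $s>0$ small. Since $K'(1)>0$, both $1/q$ and $1/K(q)$ lie in $[1+c_2s,\,1+C_2s]$, where $c_2,C_2>0$ depend only on $K'(1)$.

Take $s$ so small that $C_2s\leq\epsilon$. Then pairs with $|x-y|\geq\ell$ do not contribute to the excess of $w_j^{[q]}$. As $w_j$ is $1$-Lipschitz, the remaining pairs give
\[
E(w_j^{[q]},1)\leq C_2s\ell.
\]
We apply Proposition \ref{Pro:lip} in the balls $B_{1/2}(z)$ with $z\in B_{1/2}$. It shows that $w_j^{[q]}$ is $(1+CC_2s\ell)$-Lipschitz in $B_{1/2}$, with $C$ universal. Hence the Lipschitz constant of $w$ in $B_{R_j/2}$ is at most
\[
\frac{1+CC_2s\ell}{1+c_2s}.
\]
This number does not depend on $j$, and it is less than $1$ if $\ell<c_2/(CC_2)$. This contradicts the choice of $q_*$.

\emph{Step 2: $w_\infty$ is linear.} Let $\nu=(x-y)/|x-y|$. The function $w_\infty$ is affine with slope $1$ on the segment $[y,x]$. Choose $z$ in the open segment with $w_\infty(z)\neq0$, and let $U$ be the component of $\{w_\infty\neq0\}$ containing $z$.

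In $U$, the function $w_\infty$ is $C^1$ and $\partial_\nu w_\infty$ satisfies the homogeneous Pucci inequalities \cite[Section 5.3]{CC}. This derivative attains its maximum value $1$ at $z$. By the strong maximum principle, $\partial_\nu w_\infty\equiv1$ in $U$. Since $|Dw_\infty|\leq1$, the function $w_\infty$ agrees in $U$ with an affine function $L$ of gradient $\nu$. As $w_\infty=0$ on $\partial U$, the set $U$ is one of the half-spaces $\{\pm L>0\}$.

Suppose $U=\{L>0\}$. In $\{L<0\}$ we have $w_\infty\geq L$, by the Lipschitz bound. There
\[
V=\min\{w_\infty,0\}-L
\]
is a nonnegative supersolution of $F(D^2V)=0$. If $V\not\equiv0$, Hopf's lemma gives $c\in(0,1)$ such that $w_\infty\geq L_+-(1-c)L_-$ near a point of $\{L=0\}$. Then (S3) yields $1\leq K(1-c)$, which contradicts \ref{A4}. So $V\equiv0$, that is, $w_\infty=L$.

If $U=\{L<0\}$ and $w_\infty\neq L$, the same argument gives $w_\infty\leq(1-c)L_+-L_-$ near a point of $\{L=0\}$. This leads to $1-c\geq K(1)=1$, again a contradiction. Since $w_\infty(0)=0$, we conclude that $w_\infty(x)=x\cdot\nu$.

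\emph{Step 3: conclusion.} For large $j$, the function $w_j=u_{0,R_j,q_*}$ satisfies the hypothesis of Corollary \ref{Cor:flat}. So there are two-plane solutions $U_j$, with negative slope parameter in $[q_*/2,2q_*]$, such that
\[
|u-U_j|\leq CR_j^{-\theta}|x|^{1+\theta}\quad\mbox{ in } B_{R_j}.
\]
Letting $j\to\infty$ along a subsequence shows that $u$ is a two-plane solution.
\end{proof}

\section{Gradient regularity}\label{Section:gradient}

\begin{proof}[Proof of Theorem \ref{Thm:FB}]
The two alternatives clearly exclude each other. Suppose that (i) fails. Then $\sup_{B_{r_k}(x_0)}u_-\geq cr_k$ for some $c>0$ and some sequence $r_k\to0$. By Theorem \ref{Thm:Lip}, a subsequence of $u(x_0+r_k\,\cdot)/r_k$ converges locally uniformly to a Lipschitz function $u_0$ on $\Rr^d$. It satisfies $u_0(0)=0$ and $(u_0)_-\not\equiv0$.

By \eqref{eq:scaling} and Lemma \ref{Lm:stability}, applied on arbitrarily large balls, $u_0$ is a global solution with operator $F(\cdot,x_0)$, law $G(\cdot,x_0)$ and zero right-hand side. Theorem \ref{Thm:Liouville} provides $q>0$ and $\nu$ such that $u_{x_0,r_k,q}\to x\cdot\nu$.

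Fix $\rho=r_k$ with $k$ large. By continuity, the hypothesis of Corollary \ref{Cor:flat} holds at every $z\in\Gamma$ close to $x_0$. Hence
\begin{align}\label{eq:expansion}
|u(x)-U_z(x)|\leq C|x-z|^{1+\theta}\quad\mbox{ in } B_\rho(z),
\end{align}
uniformly for such $z$, with $q_z\geq q/2$ and $|\nu_z-\nu|\leq1/4$. Comparing \eqref{eq:expansion} at two points $z,z'\in\Gamma$, in a ball of radius $2|z-z'|$, gives
\[
|(z'-z)\cdot\nu_z|\leq C|z-z'|^{1+\theta},\qquad|\nu_z-\nu_{z'}|+|q_z-q_{z'}|\leq C|z-z'|^\theta.
\]
By \eqref{eq:expansion} at $x_0$, the function $u$ changes sign along every line parallel to $\nu$ that passes near $x_0$. By the first inequality above, each such line meets $\Gamma$ only once near $x_0$. Thus $\Gamma$ is a $C^{1,\theta}$ graph with normal $\nu_z$. Moreover $u^-_\nu(z)=q_z>0$ and $u^+_\nu(z)=G(q_z,z)$.

Finally, let $x\notin\Gamma$ be close to $x_0$, and let $z\in\Gamma$ realize $s=\dist(x,\Gamma)$. In $B_{s/2}(x)$ the function $U_z$ is affine, and \eqref{eq:expansion} gives $|u|\geq cs$. So in that ball
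\[
|u-U_z|\leq Cs^{1+\theta},\qquad|F(D^2(u-U_z),\cdot)|\leq Cs^{-\bar a}.
\]
Decrease $\theta$, if necessary, below $1-\bar a$ and below the exponent of the interior $C^{1,\alpha}$ estimate \cite[Theorem 8.3]{CC}. That estimate then gives
\[
|Du(x)-DU_z(x)|\leq Cs^\theta,\qquad[Du]_{C^\theta(B_{s/4}(x))}\leq C.
\]
Together with the H\"older continuity of $\nu_z$, $q_z$ and $G(q_z,z)$ along $\Gamma$, this shows that $u$ is $C^{1,\theta}$ up to $\Gamma$ from each side.
\end{proof}

\end{document}
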